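# Prime ideals in the quantized coordinate ring of a symmetric space

Claude

*Autonomous unpublished manuscript*

## Introduction

Hodges and Levasseur [HL] and Joseph [Jo] found that the primitive ideals of the generic quantized coordinate ring of a complex semisimple group can be matched with the symplectic leaves of that group. Yakimov [Y3] gave a matching which is equivariant under a maximal torus. Both sets carry a Zariski topology, and it was conjectured in [HL] that they are homeomorphic. Goodearl [G2, 9.1] extended the conjecture to generic quantized coordinate rings of affine varieties, and to all prime ideals. The published verifications known to us concern special families, such as toric varieties [GL], and groups of small rank, such as $SL_2$ [G2] and $SL_3$ [Fr]. The difficulty is that a quantum spectrum is usually known only one stratum at a time. A conjectural way to glue the strata was proposed by Brown and Goodearl [BG2].

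Let $G$ be a connected semisimple group over $\mathbb C$ and let $K$ be the fixed point subgroup of an involution. Using Letzter's quantum symmetric pairs [Le], Bao and Song [BS] defined a quantization $\mathbf A$ of $\mathbb C[K\backslash G]$ over $\mathbb Z[v,v^{-1}]$. Let $\mathbf A_q$ be its specialization at $v=q\in\mathbb C^*$. A maximal torus $T$ acts on $\mathbf A_q$. The commutator of $\mathbf A$ gives a Poisson structure on $K\backslash G$, whose $T$-orbits of leaves were determined by Evens and Lu [EL], [Lu]. For $q$ a root of $1$ of suitable odd order, Song and Zhang [SZ] related these orbits to the representations of $\mathbf A_q$.

Our aim is to settle Goodearl's conjecture for all these symmetric spaces.

(I) *If $q$ is not a root of $1$, there is a $T$-equivariant homeomorphism from the space of prime ideals of $\mathbf A_q$ onto the space of Poisson prime ideals of $\mathbb C[K\backslash G]$. It identifies the space of primitive ideals of $\mathbf A_q$ with the space of symplectic leaves of $K\backslash G$.*

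There is no restriction on the type or the rank, and $q$ may be algebraic. The proof also gives a rule for all inclusions between prime ideals (see 5.4).

The argument is arranged as follows.

In §1 we study quantized Richardson varieties inside a Schubert cell. Their dual canonical bases are stable under multiplication by extremal matrix coefficients. (For quantum unipotent groups this property is due to Kimura [Ki].) We deduce that the orders of vanishing of the basis elements at $v=1$ define valuations for every value of $v$.

In §2 we show that the centres attached to the strata are spanned by basis elements and do not depend on $q$.

In §3 we determine the inclusions between primes in different strata (see 3.3). The answer has the form suggested in [BG2].

In §4 we identify a localization of $\mathbf A_q$ with one of the algebras of §2. (This localization was introduced, over $\mathbb Z[v,v^{-1}]$, in [SZ, Theorem B].) By reduction to a root of $1$ in a finite field we also show that $\mathbf A_q$ has no non-trivial ideal stable under the quantum group.

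In §5 we use the universal $K$-matrix to show that no prime ideal is lost in the localization, and we prove (I).

## Contents

1. The algebras $\mathbf C_y$, $\mathbf C_y^\circ$.
2. The elements $z_\gamma$ of $\mathbf D_y^\circ$.
3. The spectrum of $\mathbf D_q$.
4. The algebra $\mathbf A_q$.
5. From the open orbit to the symmetric space.

## 1. The algebras $\mathbf C_y$, $\mathbf C_y^\circ$

**1.1.** This section attaches an algebra with a basis to each Bruhat interval and constructs valuations on it.

Let $B=TN$, $B^-=TN^-$ be opposite Borel subgroups of $G$. Let $Q\subset X\subset P$ be the root lattice, the character lattice of $T$ and the weight lattice. Let $P^+$ be the set of dominant weights and let $\rho$ be half the sum of the positive roots. Let $W$ be the Weyl group, with length function $l$, Bruhat order $\le$ and longest element $w_0$. In §§1–3 we take $G$ simply connected, so that $X=P$.

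For quantum groups we follow [L1]. The form $(\,,)$ on $P$ is given by $(\alpha_i,\alpha_j)=i\cdot j$ for $i,j\in I$. In $\mathbf U$ we have
$$\Delta(E_i)=E_i\otimes1+\tilde K_i\otimes E_i,\qquad \Delta(F_i)=F_i\otimes\tilde K_i^{-1}+1\otimes F_i .$$
We write $\dot{\mathbf U}$ for the modified form, $\mathbf B$ for the canonical basis of $\mathbf f$, and $|b|\in Q$ for the weight of $b\in\mathbf B$. For $\lambda\in P^+$ let $\Lambda_\lambda$ be the simple module with highest weight vector $\eta_\lambda$. Let $\eta_{y\lambda}$ be its canonical basis vector of weight $y\lambda$, for $y\in W$. Integral forms are the spans of the canonical bases.

Let $\mathcal A=\mathbb C[v^{\pm1/d}]$, where $d$ is divisible enough for all the powers of $v$ below to lie in $\mathcal A$. A number $q\in\mathbb C^*$ always comes with a choice of $q^{1/d}$, and "$q=1$" means $q^{1/d}=1$. A subscript $q$ denotes specialization.

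**1.2.** Let $\mathbf O^\pm$ be the $\mathcal A$-algebra of linear forms on $\dot{\mathbf U}^\pm=\bigoplus_{\mu\in P}\mathbf U^\pm1_\mu$ with basis $(b^\pm1_\mu)^*$, as in [L2, 3.5]. Its product is the transpose of $\Delta$. Put $e_\mu=1_\mu^*$. The formulas for $\Delta$ give

(a) $(b^+1_\mu)^*e_\kappa=(b^+1_{\mu+\kappa})^*=v^{-(|b|,\kappa)}e_\kappa(b^+1_\mu)^*$,

(b) $e_\kappa(b^-1_\mu)^*=(b^-1_{\mu+\kappa})^*=v^{(|b|,\kappa)}(b^-1_\mu)^*e_\kappa$.

Let $r_b^{b',b''}$ be the structure constants of the comultiplication $r$ of $\mathbf f$. By [L1, 3.1.5, 1.2.11],
$$(b'^+1_{\mu'})^*(b''^+1_{\mu''})^*=v^{(|b''|,\mu')}\sum_b r_b^{b',b''}(b^+1_{\mu'+\mu''})^*,$$
$$r_b^{b'',b'}(v^{-1})=v^{-(|b'|,|b''|)}r_b^{b',b''}(v).$$
From now on a *basis element* of $\mathbf O^+$ is one of the rescaled elements $v^{(|b|,\mu)/2+(|b|,|b|)/4}(b^+1_\mu)^*$. The last two formulas give:

(c) *The $\mathbb C$-linear map $x\mapsto\bar x$ of $\mathbf O^+$ which inverts $v^{1/d}$ and fixes the basis elements is a ring anti-automorphism.*

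**1.3.** Let $\mathbf R=\bigoplus_{\lambda\in P^+}\operatorname{Hom}_{\mathcal A}(\Lambda_{\lambda,\mathcal A},\mathcal A)$. Its product is the transpose of the module maps $\Lambda_{\lambda+\lambda'}\to\Lambda_\lambda\otimes\Lambda_{\lambda'}$ with $\eta_{\lambda+\lambda'}\mapsto\eta_\lambda\otimes\eta_{\lambda'}$. A linear form supported on the $\mu$-weight space of $\Lambda_\lambda$ is said to have *degree* $\lambda$, *weight* $\mu$ and *bidegree* $(\lambda,\mu)$.

By induction on $l(y)$, the maps above take $\eta_{y(\lambda+\lambda')}$ to $\eta_{y\lambda}\otimes\eta_{y\lambda'}$. We thus get algebra homomorphisms
$$\phi_y^\pm:\mathbf R\to\mathbf O^\pm,\qquad \phi_y^\pm(\xi)(u)=\xi(u\eta_{y\lambda})\quad(\xi\text{ of degree }\lambda).$$
By [Ka, 8.2.2] and [L1, 25.2.6], for a fixed sign the non-zero vectors $b^\pm\eta_{y\lambda}$, $b\in\mathbf B$, are distinct elements of the canonical basis of $\Lambda_\lambda$. Hence:

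(a) *$\phi_y^\pm$ takes each element of the dual canonical basis of $\mathbf R$ to $0$ or to some $(b^\pm1_\mu)^*$, and the non-zero images are distinct.*

Let $c_y^\lambda\in\mathbf R$ be the element of the dual canonical basis dual to $\eta_{y\lambda}$. Then $\phi_y^\pm(c_y^\lambda)=e_{y\lambda}$. For $x$ of bidegree $(\lambda',\mu')$, 1.2(a),(b) give

(b) $c_y^\lambda x\equiv v^{(y\lambda,\mu')-(\lambda,\lambda')}xc_y^\lambda \pmod{\ker\phi_y^+}$,

(c) $c_y^\lambda x\equiv v^{(\lambda,\lambda')-(y\lambda,\mu')}xc_y^\lambda \pmod{\ker\phi_y^-}$.

**1.4.** We fix $w\in W$ until the end of §3. Let $\mathbf C=\sum_\mu\phi_w^+(\mathbf R)e_\mu$. This subalgebra of $\mathbf O^+$ is obtained from $\mathbf R/\ker\phi_w^+$ by inverting the $c_w^\lambda$. We put $c_w^\lambda=e_{w\lambda}$ for all $\lambda\in P$. The bigrading extends to $\mathbf C$: the element $(b^+1_\mu)^*$ has bidegree $(w^{-1}\mu,\mu+|b|)$. Thus:

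(a) *If the component of $\mathbf C$ of bidegree $(\lambda,\mu)$ is non-zero, then $\mu-w\lambda$ is a sum of simple roots. For $\mu=w\lambda$ this component is $\mathcal Ac_w^\lambda$.*

For $y\le w$ let $\mathbf I_y=\sum_\mu\phi_w^+(\ker\phi_y^-)e_\mu$, a two-sided ideal of $\mathbf C$, and let $\mathbf C_y=\mathbf C/\mathbf I_y$. By 1.3(a) and 1.2(a), both $\mathbf C$ and $\mathbf I_y$ are spanned by basis elements. So $\mathbf C_y$ inherits a basis and the map $x\mapsto\bar x$. We keep the same notation for the images of elements and ideals in $\mathbf C_y$.

**1.5.** We recall the classical facts which we need. The algebra $\mathbf C_1$ is the coordinate ring of $BwB/N$, and $\mathbf C_{y,1}$ is that of the scheme
$$V_y=(BwB\cap\overline{B^-yB})/N .$$
Let $\Pi_y$ be the set of positive roots $\beta$ with $s_\beta y\le w$ and $l(s_\beta y)=l(y)+1$.

(a) *$V_y$ is a normal irreducible variety, and $V_{y'}\subset V_y$ if and only if $y\le y'$. For $\lambda\in P^+$ the divisor of $c_y^\lambda$ on $V_y$ is $\sum_{\beta\in\Pi_y}\langle y\lambda,\beta^\vee\rangle V_{s_\beta y}$.*

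See [BL, §§1, 2]. (The product $(N^-\cap wN^-w^{-1})\times V_y$ is an open subset of $\overline{B^-yB}/N$. So reducedness, normality and the multiplicities follow from the normality of Schubert varieties and Chevalley's formula.)

By a theorem of Dyer (see [DH, §3]), for any $u\in W$ the positive roots $\beta$ with $l(s_\beta u)=l(u)-1$ span the extreme rays of the cone generated by the inversions of $u$. Taking $u=yw_0$ we obtain:

(b) *For $\beta\in\Pi_y$ there is $\lambda\in P$ with $\langle y\lambda,\beta^\vee\rangle=0$ and $\langle y\lambda,\beta'^\vee\rangle>0$ for all $\beta'\in\Pi_y-\{\beta\}$.*

**1.6.** We show:

(a) *For $\lambda\in P^+$, multiplication by $c_y^\lambda$ maps the basis of $\mathbf C_y$ injectively into itself, up to powers of $v$.*

Up to a power of $v$, a basis element of $\mathbf C_y$ is the class of $\phi_w^+(x)e_\mu$, where $x\notin\ker\phi_y^-$ is in the dual canonical basis of $\mathbf R$. By 1.2(b) and 1.3(a), $c_y^\lambda x$ is congruent modulo $\ker\phi_y^-$ to an element of the dual canonical basis. So the product in $\mathbf C_y$ is $0$ or a power of $v$ times a basis element. Now $c_y^\lambda$ is a non-zero element of the domain $\mathbf C_{y,1}$. This excludes $0$ and gives the injectivity.

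By (a) and 1.3(c), the $c_y^\lambda$ are normal non-zero-divisors in $\mathbf C_y$ and in all its specializations. Let $\mathbf C_y^\circ$ be the algebra obtained by inverting them. It contains units $c_y^\lambda$ for all $\lambda\in P$, and 1.3(c) holds for them as an equality. The map $x\mapsto\bar x$ extends to $\mathbf C_y^\circ$.

Each product of a basis element of $\mathbf C_y$ with some $c_y^\lambda$ has a unique bar-invariant multiple by a power of $v$. By (a), these multiples form a basis $\mathbf B_y^\circ$ of $\mathbf C_y^\circ$ which contains the basis of $\mathbf C_y$. We write $[x:b]$ for the coefficient of $b\in\mathbf B_y^\circ$ in $x$.

For $\beta\in\Pi_y$ and $b\in\mathbf B_y^\circ$, let $o_\beta(b)$ be the order along $V_{s_\beta y}$ of the rational function $b|_{v=1}$ on $V_y$. For $x$ in $\mathbf C_y^\circ$ or in $\mathbf C_{y,q}^\circ$ we set
$$o_\beta(x)=\min\{o_\beta(b);\ [x:b]\ne0\},\qquad o_\beta(0)=\infty .$$
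Whether a basis element lies in a submodule spanned by basis elements can be tested at $v=1$. Hence 1.5(a) gives:

(b) *$\mathbf C_y$ is spanned by the $b\in\mathbf B_y^\circ$ with $o_\beta(b)\ge0$ for all $\beta\in\Pi_y$. Among these, the $b$ with $o_\beta(b)>0$ span $\mathbf I_{s_\beta y}$. Also, $\mathbf I_y\subset\mathbf I_{y'}$ if and only if $y\le y'$.*

**Proposition 1.7.** *For any $q\in\mathbb C^*$ the ring $\mathbf C_{y,q}^\circ$ is a domain, and $o_\beta(xx')=o_\beta(x)+o_\beta(x')$ in it for all $\beta\in\Pi_y$.*

We use descending induction on $l(y)$. The algebra $\mathbf C_w$ is the group algebra of $P$. Assume that $y<w$, so that $\Pi_y\neq\emptyset$. Let $\beta\in\Pi_y$ and $y'=s_\beta y$.

Let $c=c_y^\lambda$ with $\lambda$ as in 1.5(b). Let $t=c_y^\kappa$, where $\kappa\in P$ satisfies $\langle y\kappa,\beta^\vee\rangle=1$. By 1.6(b) we have $c\in\mathbf C_y$. The subalgebra $\mathbf F=\mathbf C_y[c^{-1}]$ is spanned by the $b$ with $o_\beta(b)\ge0$, and $\mathbf I_{y'}[c^{-1}]$ is spanned by those with $o_\beta(b)>0$.

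Multiplication by $t$ permutes $\mathbf B_y^\circ$ up to powers of $v$ and raises $o_\beta$ by $1$. Hence
$$t^m\mathbf F=\mathbf Ft^m=\{x;\ o_\beta(x)\ge m\},\qquad \mathbf F/t\mathbf F=\mathbf C_{y'}[c^{-1}].\tag a$$
These equalities persist at $v=q$. So $\mathbf F_q/t\mathbf F_q$ is a non-zero localization of $\mathbf C_{y',q}$ at a normal element. It is a domain by the induction hypothesis. Therefore $o_\beta$ is additive on products, and $\mathbf C_{y,q}^\circ$ is a domain. ∎

**Lemma 1.8.** *Any bihomogeneous unit $z$ of $\mathbf C_{y,q}^\circ$ is a scalar multiple of some $b\in\mathbf B_y^\circ$. This $b$ is a unit of $\mathbf C_y^\circ$.*

If $[z:b]\ne0$ then $o_\beta(z^{-1}b)\ge0$ for all $\beta$, by 1.7. So $z^{-1}b$ lies in $\mathbf C_{y,q}$ and has bidegree $(0,0)$. By 1.4(a) it is a scalar.

Likewise $z^{-1}$ is a multiple of some $b'\in\mathbf B_y^\circ$, and $o_\beta(b)+o_\beta(b')=0$ for all $\beta$. By 1.7(a) and 1.4(a), the products $bb'$ and $b'b$, computed over $\mathcal A$, lie in $\mathcal A$. By 1.7 they vanish at no point of $\mathbb C^*$. Hence they are units. ∎

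## 2. The elements $z_\gamma$ of $\mathbf D_y^\circ$

**2.1.** We now stratify the spectra of certain subalgebras of $\mathbf C_q$ and compute the centres attached to the strata.

Fix a subgroup $\Xi$ of $P$. Let $\mathbf D,\mathbf D_y,\mathbf D_y^\circ$ be the sums of the components of $\mathbf C,\mathbf C_y,\mathbf C_y^\circ$ with degree in $\Xi$. We write $\mathbf I_y$ also for $\mathbf I_y\cap\mathbf D$ and for its specializations. Note that $\mathbf D_y^\circ$ is obtained from $\mathbf D_y$ by inverting $c_y^\rho c_w^{-\rho}$.

We call $q$ *admissible* if $q$ is not a root of $1$ or if $q=1$. At $q=1$ our algebras are commutative and have the Poisson bracket $\{x,x'\}=\frac{xx'-x'x}{v-1}\big|_{v=1}$. **When $q=1$, the words "ideal", "prime" and "central" mean Poisson ideal, prime Poisson ideal and Poisson central.** A relation $xx'=v^nx'x$ gives $\{x,x'\}=nxx'$, so the two cases can be treated together.

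The words "graded" and "homogeneous" refer to the weight alone. In the rest of §2 and in §3, $q$ is admissible unless otherwise stated.

**2.2.** The degree $0$ part $\mathbf C_q^0$ of $\mathbf C_q$ is the quantized coordinate ring of the Schubert cell $BwB/B$. It is noetherian, and its graded primes are exactly the $\mathbf I_y\cap\mathbf C_q^0$, $y\le w$. For $q\ne1$ this is due to Gorelik and Yakimov ([Gk], [Y1, 1.1], [Y2, 3.1]). For $q=1$ it holds because the $T$-orbits of symplectic leaves of $G/B$ are the open Richardson varieties [GY, 0.4].

The algebra $\mathbf D_q$ is a skew Laurent extension of $\mathbf C^0_q$, hence is noetherian. We show:

(a) *The graded primes of $\mathbf D_q$ are the $\mathbf I_y$, $y\le w$.*

These ideals are prime by 1.7. Let $J$ be a graded prime. For $\xi\in\Xi$ it is stable under conjugation by $c_w^\xi$; if $q=1$ we use instead the derivation $c_w^{-\xi}\{c_w^\xi,\cdot\}$. By 1.3(b), the eigenvalue in bidegree $(\lambda,\mu)$ determines $(w\xi,\mu)-(\xi,\lambda)$. Since $\lambda\in\Xi$ and the form is definite, $J$ is bigraded. Thus $J=\bigoplus_\xi J^0c_w^\xi$ with $J^0=J\cap\mathbf C_q^0$.

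Every graded ideal of $\mathbf C_q^0$ extends to $\mathbf D_q$ in this way, compatibly with products. Primeness of a graded ideal can be tested on graded ideals, so $J^0$ is prime. This proves (a).

**2.3.** By 2.2(a) and 1.6(b), every non-zero graded prime of $\mathbf D_{y,q}$ contains $c_y^\rho c_w^{-\rho}$. So $\mathbf D_{y,q}^\circ$ has no graded ideals other than $0$ and itself. Let $Z_{y,q}$ be its centre. The stratification theory of [BG1, II.3] and [G1, §3, 4.2] gives:

(a) *The non-zero homogeneous elements of $Z_{y,q}$ are units, and $\mathbf D_{y,q}^\circ$ is free over $Z_{y,q}$. The map $\mathfrak p\mapsto\mathfrak p\mathbf D_{y,q}^\circ$ is a bijection from $\operatorname{Spec}Z_{y,q}$ onto the set of primes of $\mathbf D_{y,q}^\circ$.*

Let $J_q(y,\mathfrak p)$ be the inverse image of $\mathfrak p\mathbf D_{y,q}^\circ$ in $\mathbf D_q$. The largest graded ideal contained in a prime is prime. Hence:

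(b) *Each prime of $\mathbf D_q$ is $J_q(y,\mathfrak p)$ for a unique pair $(y,\mathfrak p)$. Its largest graded ideal is $\mathbf I_y$.*

The weight $0$ part of $Z_{y,q}$ is a field of at most countable dimension over $\mathbb C$, hence is $\mathbb C$. So the weight spaces of $Z_{y,q}$ have dimension at most $1$. A homogeneous central element commutes with the $c_w^\xi$, so it is bihomogeneous, as in 2.2. By 1.8, $Z_{y,q}$ is therefore spanned by elements of $\mathbf B_y^\circ$ which are units of $\mathbf C_y^\circ$.

**Lemma 2.4.** *Let $\beta\in\Pi_y$, $y'=s_\beta y$ and $n=\langle y\rho,\beta^\vee\rangle>0$. Let $h=c_y^{-\rho}c_{y'}^\rho\in\mathbf D_y^\circ$. If $x\in\mathbf B_y^\circ$ has weight $\gamma$ and $o_\beta(x)=m$, then over $\mathcal A$ we have*
$$o_\beta\big(hx-v^{n((\beta,\gamma)-m(\beta,\beta))}xh\big)>m-n .$$

Let $\mathbf F$ and $t=c_y^\kappa$ be as in 1.7, and put $a=c_{y'}^\rho$. Let $\lambda$ be the degree of $x$. Write $x=x_0t^m$, where $x_0\in\mathbf F$ has bidegree $(\lambda-m\kappa,\gamma-my\kappa)$. By 1.7(a) and by 1.3(c) for $y'$,
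$$ax_0\equiv v^{(\rho,\lambda-m\kappa)-(y'\rho,\gamma-my\kappa)}x_0a\pmod{t\mathbf F}.$$
By 1.3(c) for $y$ we have $at=v^{(y\kappa,y'\rho)-(\kappa,\rho)}ta$. Since $y'\rho=y\rho-n\beta$, the last exponent is $-n(\beta,\beta)/2$. Thus
$$ax\equiv v^{(\rho,\lambda)-(y\rho,\gamma)+n(\beta,\gamma)-mn(\beta,\beta)}xa\pmod{t^{m+1}\mathbf F}.$$
It remains to multiply on the left by $c_y^{-\rho}$ and to use 1.3(c) once more. ∎

**Proposition 2.5.** *Let $b\in\mathbf B_y^\circ$ have weight $\gamma$. Assume that $b\in Z_{y,q}$ for one admissible $q$. Then:*

(a) *$o_\beta(b)=\langle\gamma,\beta^\vee\rangle/2$ for all $\beta\in\Pi_y$;*

(b) *$b^2$ is a unit of $\mathcal A$ times $m_\gamma:=c_w^{w^{-1}\gamma}c_y^{y^{-1}\gamma}$;*

(c) *$b$ lies in the centre of the $\mathcal A$-algebra $\mathbf D_y^\circ$.*

Apply 2.4 with $x=b$. Since $c_{y'}^\rho$ is non-zero in $\mathbf C_{y',q}$, we have $o_\beta(bh)=m-n$ in $\mathbf C_{y,q}^\circ$. As $b$ is central at $q$, the exponent in 2.4 must vanish. (If $q=1$, first divide by $v-1$; this is allowed because $t^{m-n+1}\mathbf F$ is a direct summand.) This is (a).

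By (a) and 2.3, $b^2c_y^{-y^{-1}\gamma}$ is a unit of $\mathbf C_y^\circ$ which lies in $\mathbf C_y$ together with its inverse. It has weight $\gamma$. Now (b) follows from 1.4(a).

By 1.3(b),(c), for $x$ of degree $\lambda$ we have
$$m_\gamma x=v^{(y^{-1}\gamma-w^{-1}\gamma,\lambda)}xm_\gamma.\tag d$$
Since $m_\gamma$ is central at $q$, the exponent vanishes for $\lambda\in\Xi$. So $b^2$ is central over $\mathcal A$. Conjugation by $b$ is then an involution of the free $\mathcal A$-module $\mathbf D_y^\circ$ which becomes the identity at $v=1$. Its $(-1)$-eigenspace is a direct summand which vanishes at $v=1$, hence is $0$. This proves (c). ∎

**2.6.** By 2.3 and 2.5(c), the set of weights of $Z_{y,q}$ is a subgroup $L_y$ of $P$ which does not depend on $q$. For $\gamma\in L_y$ there is a unique central basis element $z_\gamma\in\mathbf D_y^\circ$ of weight $\gamma$.

We have $z_\gamma z_\delta=uz_{\gamma+\delta}$ for a unit $u$ of $\mathcal A$. The three basis elements are central and bar-invariant, so $\bar u=u$, that is, $u\in\mathbb C^*$. Thus:

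(a) *$Z_y=\bigoplus_{\gamma\in L_y}\mathbb Cz_\gamma$ is a $\mathbb C$-subalgebra of $\mathbf D_y^\circ$ which maps isomorphically onto $Z_{y,q}$ for every admissible $q$.*

It is a Laurent polynomial algebra in $\operatorname{rk}L_y$ variables. We identify $Z_{y,q}$ with $Z_y$. We show:

(b) *$\gamma\in P$ lies in $L_y$ if and only if $\frac12(w^{-1}+y^{-1})\gamma\in\Xi$, $(w^{-1}-y^{-1})\gamma\perp\Xi$, and $m_\gamma$ is a square in $\mathbf C_{y,1}^\circ$.*

The conditions are necessary by 2.5(b),(d). Conversely, if they hold, a square root of $m_\gamma$ lies in $\mathbf D_{y,1}^\circ$ and has weight $\gamma$. It is central because its square is.

Note that the last condition in (b) always holds for $\gamma\in2P$.

## 3. The spectrum of $\mathbf D_q$

**3.1.** Here we glue the strata of §2. Let $y\le y'\le w$ and let $\pi:\mathbf D_y\to\mathbf D_{y'}$ be the natural map. We set
$$\Pi_{y,y'}=\{\beta\in\Pi_y;\ s_\beta y\le y'\},$$
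$$M=\{\gamma\in L_y;\ \langle\gamma,\beta^\vee\rangle\ge0\text{ for all }\beta\in\Pi_{y,y'}\},\qquad M^0=M\cap(-M),$$
and $Z_{y,y'}=\bigoplus_{\gamma\in M}\mathbb Cz_\gamma$. We show:

(a) *For any finite subset of $M$ there is a basis element $a$ of $\mathbf D_y$ such that $\pi(a)\ne0$ and $z_\gamma a\in\mathbf D_y$ for all $\gamma$ in that subset.*

For each $\beta\in\Pi_y-\Pi_{y,y'}$ choose a basis element of degree $0$ in $\mathbf I_{s_\beta y}$ but not in $\mathbf I_{y'}$. By 1.7, the product of the $n$-th powers of these elements is not in $\mathbf I_{y'}$. Some basis element $a\notin\mathbf I_{y'}$ occurs in it, and $o_\beta(a)\ge n$ for all these $\beta$. For large $n$, (a) follows from 2.5(a) and 1.6(b).

**Lemma 3.2.** *There is a homomorphism of $\mathbb C$-algebras $g_{y,y'}:Z_{y,y'}\to Z_{y'}$ with the following properties.*

(a) *If $\gamma\in M-M^0$ then $g_{y,y'}(z_\gamma)=0$. If $\gamma\in M^0$ then $g_{y,y'}(z_\gamma)$ is non-zero of weight $\gamma$.*

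(b) *Let $q$ be admissible and $\gamma\in M$. If $x$ and $z_\gamma x$ lie in $\mathbf D_{y,q}$, then $\pi(z_\gamma x)=g_{y,y'}(z_\gamma)\pi(x)$.*

We write $g=g_{y,y'}$. Let $\gamma\in M$. Choose $a$ as in 3.1(a) for $\{\gamma,-\gamma\}\cap M$, and put $a'=\pi(z_\gamma a)$.

If $\gamma\notin M^0$ then $o_\beta(z_\gamma a)>0$ for some $\beta\in\Pi_{y,y'}$, so $a'=0$. We set $g(z_\gamma)=0$.

Let $\gamma\in M^0$. Then $a'\pi(z_\gamma^{-1}a)=\pi(a)^2$. By 1.7, $a'$ is non-zero at every point of $\mathbb C^*$. Since $z_\gamma$ is central, $a'x\pi(a)=\pi(a)xa'$ for all $x\in\mathbf D_{y'}$.

Suppose that $q$ is not a root of $1$. Then $\zeta=\pi(a)^{-1}a'$ is central in the division ring of fractions of $\mathbf D_{y',q}$. The set of $x\in\mathbf D_{y',q}^\circ$ with $\zeta x\in\mathbf D_{y',q}^\circ$ is a non-zero graded ideal, so it contains $1$. Hence $\gamma\in L_{y'}$, and $\zeta$ is a multiple of the basis element $z'_\gamma$ of $Z_{y'}$ of weight $\gamma$.

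This holds for infinitely many $q$. Hence $a'=u\,z'_\gamma\pi(a)$ with $u$ in the fraction field of $\mathcal A$. Both $a'$ and $z'_\gamma\pi(a)$ are non-zero at every point of $\mathbb C^*$, so $u$ is a unit of $\mathcal A$. Both are bar-invariant, so $u\in\mathbb C^*$. We set $g(z_\gamma)=uz'_\gamma$.

In both cases $\pi(z_\gamma a)=g(z_\gamma)\pi(a)$ over $\mathcal A$. For $x$ as in (b) we have $\pi(z_\gamma x)\pi(a)=\pi(x)\pi(z_\gamma a)$, and (b) follows by cancelling $\pi(a)$. Finally, (b) and 3.1(a) show that $g$ is multiplicative. ∎

**Theorem 3.3.** *Let $q$ be admissible, $\mathfrak p\in\operatorname{Spec}Z_y$ and $\mathfrak p'\in\operatorname{Spec}Z_{y'}$. Then $J_q(y,\mathfrak p)\subset J_q(y',\mathfrak p')$ if and only if*
$$y\le y'\quad\text{and}\quad g_{y,y'}(\mathfrak p\cap Z_{y,y'})\subset\mathfrak p' .\tag a$$
*In particular, the ordered set of primes of $\mathbf D_q$ is independent of $q$.*

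By 2.3(b), an inclusion forces $y\le y'$. We assume this and regard the two primes as ideals $J,J'$ of $\mathbf D_{y,q}$. A homogeneous element $a$ with $\pi(a)\ne0$ does not lie in $J'$.

Assume that $J\subset J'$ and let $f\in\mathfrak p\cap Z_{y,y'}$. Choose $a$ as in 3.1(a) for the weights of $f$. Then $fa\in J$, so $g(f)\pi(a)=\pi(fa)$ lies in the prime $\mathfrak p'\mathbf D_{y',q}^\circ$. Since $g(f)$ is central and $a\notin J'$, we get $g(f)\in\mathfrak p'$.

Conversely, assume that (a) holds and that there is $x\in J-J'$. By the freeness in 2.3(a), $J'$ is the intersection of the primes attached to the maximal ideals containing $\mathfrak p'$. So we may assume that $\mathfrak p'$ is the kernel of a character $\chi$ of $Z_{y'}$.

Let $x=\sum_\mu x_\mu$ be the decomposition by weights. For some $\mu$ the element $x^0=\sum_{\gamma\in M^0}x_{\mu+\gamma}$ is not in $J'$. By 3.1(a), choose a basis element $a\notin J'$ such that $z_\gamma^{-1}a\in\mathbf D_y$ whenever $\gamma\in M^0$ and $x_{\mu+\gamma}\ne0$. Since $J'$ is prime, $x^0ua\notin J'$ for some homogeneous $u$. Replacing $x$ by $xua$ and shifting $\mu$, we may therefore assume that
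$$z_\gamma^{-1}x_{\mu+\gamma}\in\mathbf D_{y,q}\quad\text{for all }\gamma\in M^0 .$$
Consider the following element of $\mathbf D_{y,q}$, of weight $\mu$:
$$x'=\sum_{\gamma\in M^0}\chi(g(z_\gamma))\,z_\gamma^{-1}x_{\mu+\gamma}.$$
By 3.2(b) we have $x'\equiv x^0$ modulo $J'$. So $\pi(x')\ne0$, and there is a basis element $b\notin\mathbf I_{y'}$ of $\mathbf D_y$ with $[x':b]\ne0$. It has weight $\mu$, and $o_\beta(b)=0$ for $\beta\in\Pi_{y,y'}$ by 1.6(b).

Define a map
$$\Phi:\mathbf D_{y,q}^\circ\to Z_y,\qquad\Phi(s)=\sum_{\gamma\in L_y}[z_\gamma^{-1}s:b]\,z_\gamma .$$
The sum is finite for reasons of weight. Its terms do not change if the $z_\gamma$ are rescaled, so $\Phi$ is $Z_y$-linear. As $x\in\mathfrak p\mathbf D_{y,q}^\circ$, we have $\Phi(x)\in\mathfrak p$.

If $[z_\gamma^{-1}x:b]\ne0$ and $\beta\in\Pi_{y,y'}$, then by 1.7
$$0=o_\beta(b)\ge o_\beta(x)-o_\beta(z_\gamma)\ge-o_\beta(z_\gamma).$$
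So $\gamma\in M$ by 2.5(a), and $\Phi(x)\in\mathfrak p\cap Z_{y,y'}$. On the other hand,
$$\chi(g(\Phi(x)))=\sum_{\gamma\in M^0}\chi(g(z_\gamma))\,[z_\gamma^{-1}x_{\mu+\gamma}:b]=[x':b]\ne0 .$$
This contradicts (a). ∎

**3.4.** The next statement will be used to identify the leaves.

(a) *At any point of $\operatorname{Spec}\mathbf D_{y,1}^\circ$ the Poisson tensor has corank at most $\operatorname{rk}L_y$.*

Through the bigrading, the torus $\mathbf T$ with character lattice $\Xi\oplus P$ acts on this variety. The degree $0$ part gives a Poisson map onto the open Richardson variety, which is a principal bundle under a subtorus of $\mathbf T$. The base is a single $T$-orbit of leaves (see 2.2). So each tangent space is spanned by Hamiltonian vectors and by the image of $\operatorname{Lie}\mathbf T$.

A covector in the kernel of the Poisson tensor is thus determined by its restriction $(\lambda,\mu)\in(\Xi\oplus P)\otimes\mathbb C$ to $\operatorname{Lie}\mathbf T$. It kills the Hamiltonian vector of $c_w^\kappa c_y^{\kappa'}$ whenever $\kappa+\kappa'\in\Xi$. By 1.3(b),(c) this means
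$$(w\kappa-y\kappa',\mu)=(\kappa-\kappa',\lambda).$$
Taking $\kappa'=-\kappa$ gives $(w^{-1}+y^{-1})\mu=2\lambda$. Taking $\kappa'=\kappa\in\Xi$ gives $(w^{-1}-y^{-1})\mu\perp\Xi$. By 2.6(b) the solutions form a space of dimension $\operatorname{rk}L_y$. This proves (a).

## 4. The algebra $\mathbf A_q$

**4.1.** This section relates the quantized symmetric space to §2 and proves a simplicity property. The group $G$ is no longer assumed to be simply connected.

Let $K=G^\theta$, where $\theta$ has Satake diagram $(I=I_\circ\sqcup I_\bullet,\tau)$. We choose $T$ and $B$ so that $\theta=-w_\bullet\tau$ on $X$, where $w_\bullet$ is the longest element attached to $I_\bullet$. The elements $w_0,w_\bullet,\tau$ commute and preserve $(\,,)$. From now on
$$w=w_0w_\bullet,\qquad\Xi=(1-\theta)X,\qquad\Xi^+=\Xi\cap P^+ .$$
We have $w\Xi=\Xi$, and $\Xi$ is orthogonal to $\alpha_j$ for $j\in I_\bullet$. The weight $(1-\theta)2\rho\in\Xi^+$ is positive on $\alpha_i^\vee$ for all $i\in I_\circ$.

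Let $\mathbf U^\imath\subset\mathbf U$ be the quantum symmetric pair subalgebra, with the parameters used in [BS], [SZ]. It satisfies $\Delta(\mathbf U^\imath)\subset\mathbf U^\imath\otimes\mathbf U$ and contains $E_j,F_j,\tilde K_j^{\pm1}$ for $j\in I_\bullet$. Its modified form $\dot{\mathbf U}^\imath$ has idempotents indexed by $X/\Xi$.

Let $\mathbf O$ be the quantized coordinate ring of $G$ over $\mathbb Z[v,v^{-1}]$, see [L2, 3.1]. Let $\epsilon$ be the counit. Following [BS] we set
$$\mathbf A=\{f\in\mathbf O;\ f(xu)=\epsilon(x)f(u)\text{ for all }x\in\dot{\mathbf U}^\imath,\ u\in\dot{\mathbf U}\}.$$
This is a subalgebra of $\mathbf O$. It is a module algebra for the action $(u'f)(u)=f(uu')$ of the integral form of $\dot{\mathbf U}$. In particular it is graded by $X$, and $T$ acts on $\mathbf A_q$. For a $\mathbb Z[v,v^{-1}]$-algebra $R$ we write $\mathbf A_R=R\otimes\mathbf A$.

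**4.2.** We use the following known results, over $\mathbb Z[v,v^{-1}]$.

(a) *The vector $\eta_\lambda$ generates the integral form of $\Lambda_\lambda$ over that of $\dot{\mathbf U}^\imath$. For $\lambda\in\Xi^+$ there is an integral $\dot{\mathbf U}^\imath$-invariant linear form $\delta_\lambda$ on $\Lambda_\lambda$ with $\delta_\lambda(\eta_\lambda)=1$.* ([BW, §6], [Wa, 4.3.1].)

(b) *$\mathbf A$ is a direct summand of $\mathbf O$ as a module over the ground ring, and $\mathbf A_1=\mathbb C[K\backslash G]$. Filter $\mathbf A$ by the height of the highest weights of matrix coefficients. Then $\operatorname{gr}\mathbf A=\bigoplus_{\lambda\in\Xi^+}\nabla_\lambda$, where $\nabla_\lambda$ is the dual Weyl lattice of highest weight $\lambda$.* ([BS, §§3, 4].)

Define $\psi_\lambda\in\mathbf A$ by $\psi_\lambda(u)=\delta_\lambda(u\eta_\lambda)$. For admissible $q$, (b) shows that $\mathbf A_q\cong\bigoplus_{\lambda\in\Xi^+}\Lambda_{\lambda,q}$, with highest weight vectors $\psi_\lambda$. Evaluating at $1$ we see that $\psi_\lambda\psi_\mu=\psi_{\lambda+\mu}$ and that $\psi_\lambda$ generates the highest weight space of $\nabla_\lambda$.

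So the product $\nabla_\lambda\otimes\nabla_\mu\to\nabla_{\lambda+\mu}$ in $\operatorname{gr}\mathbf A$ is, up to a unit, the transpose of one of the maps in 1.3. These are split injections on integral forms ([L1, 27.1.7], [L2, 1.13]). Hence

(c) $\nabla_\lambda\nabla_\mu=\nabla_{\lambda+\mu}$ in $\operatorname{gr}\mathbf A$.

Thus $\operatorname{gr}\mathbf A_q$ is generated by the weight vectors of finitely many $\Lambda_{\lambda,q}$. Order them by decreasing height of their weights. By the $R$-matrix relations, two of them commute up to a non-zero scalar, modulo quadratic terms involving a generator earlier than both. By [BG1, I.8.17], $\operatorname{gr}\mathbf A_q$ is noetherian. Hence:

(d) *For admissible $q$ the algebra $\mathbf A_q$ is finitely generated and noetherian.*

**4.3.** Let $S$ be the antipode. Define an algebra anti-homomorphism
$$\iota:\mathbf A_{\mathcal A}\to\mathbf O^+,\qquad\iota(f)(u)=f(S(u))\quad(u\in\dot{\mathbf U}^+).$$
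We have $\iota(\psi_\lambda)=e_{-\lambda}$. The next result is a form of [SZ, Theorem B]. We prove it in our conventions, by a triangularity argument of the kind used for groups in [L2, 3.7].

**Lemma 4.4.** *The image of $\iota$ lies in $\mathbf D$. For admissible $q$, the set $\Psi=\{\psi_\lambda;\lambda\in\Xi^+\}$ is an Ore set in $\mathbf A_q$, and $\iota$ gives an anti-isomorphism $\Psi^{-1}\mathbf A_q\to\mathbf D_q$.*

Let $\mathbf D'$ consist of the $f\in\mathbf O^+$ which vanish on $\mathbf U^+1_\mu$ for $\mu\notin\Xi$ and on $\dot{\mathbf U}^+E_j$ for $j\in I_\bullet$. The image of $\iota$ lies in $\mathbf D'$. We also have $\mathbf D\subset\mathbf D'$, since $E_j\eta_{w\lambda}=0$ for $j\in I_\bullet$, $\lambda\in P^+$.

For $\mu\in\Xi$ let $\mathbf D_{\nu,\mu}$ and $\mathbf D'_{\nu,\mu}$ be the parts supported on $\mathbf U_\nu^+1_\mu$. Choose $\lambda\in\Xi^+$ with $\langle\lambda,\alpha_i^\vee\rangle$ large compared with $\nu$, for all $i\in I_\circ$. By the presentation of $\Lambda_\lambda$, the rank of $\mathbf D'_{\nu,\mu}$ is the dimension of the $(\lambda-\nu)$-weight space of $\Lambda_\lambda$. The same holds for $\mathbf D_{\nu,\mu}$, as one sees at $v=1$: the stabilizer of $wB$ in $N$ is generated by the root subgroups attached to $I_\bullet$. Since $\mathbf D$ is a direct summand of $\mathbf O^+$, we get $\mathbf D=\mathbf D'$.

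Now specialize at $q$. The kernel of $\iota$ is graded, is stable under the $E_i$, and contains no $\psi_\lambda$. So it is $0$.

Let $m\in\Lambda_{\lambda,q}$ have weight $\lambda-\nu$, and let $f_m(u)=\delta_\lambda(um)$. Then $\iota(f_m)$ is the sum of a component in $\mathbf D_{\nu,-\lambda}$ and of components in various $\mathbf D_{\nu',\mu'}$ with $\nu'<\nu$. The first component records the coefficient of $\eta_\lambda$ in $S(u)m$, for $u\in\mathbf U_\nu^+$. It determines $m$, because $\Lambda_{\lambda,q}$ is simple. By the equality of dimensions, every element of $\mathbf D_{\nu,-\lambda}$ occurs as such a component.

By induction on $\nu$, each element of $\mathbf D_q$ is carried into $\iota(\mathbf A_q)$ by left or right multiplication by a suitable $e_{-\lambda}$, $\lambda\in\Xi^+$. The lemma follows. ∎

**Proposition 4.5.** *Let $q$ be admissible. A non-zero ideal $J$ of $\mathbf A_q$ which is stable under $\dot{\mathbf U}_q$ is equal to $\mathbf A_q$.*

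For $q=1$ this holds because $G$ is transitive on $K\backslash G$. Assume that $q\ne1$ and $J\neq\mathbf A_q$.

We have $J=\bigoplus_{\lambda\in\Sigma}\Lambda_{\lambda,q}$, where $\Sigma\ne\emptyset$, $0\notin\Sigma$ and $\Sigma+\Xi^+\subset\Sigma$. Write $\Sigma$ as a finite union of sets $\lambda_k+\Xi^+$, $k\ge1$. By transitivity there is $n\ge1$ such that, over $\mathbb Z[1/n]$ with $v=1$,
$$1=\sum_s f_s\cdot(u_s\psi_{\lambda_1}),\qquad f_s\in\mathbf A_{\mathbb Z[1/n]},\quad u_s\in\dot{\mathbf U}_{\mathbb Z}.\tag a$$

Choose a finitely generated subring $R$ of $\mathbb C$ containing $q^{\pm1}$, $(q-1)^{-1}$ and $1/n$. Put $J_R=J\cap\mathbf A_R$, with $v=q$. We take $R$ so large that $\operatorname{gr}J_R$ contains each $\nabla_{\lambda_k,R}$. By 4.2(c) we then have $\operatorname{gr}J_R=\bigoplus_{\lambda\in\Sigma}\nabla_{\lambda,R}$. So $\mathbf A_R/J_R$ is a non-zero free $R$-module. Hence:

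(b) *For any residue field $F$ of $R$, the image $J_F$ of $J_R$ is a proper $\dot{\mathbf U}_F$-stable ideal of $\mathbf A_F$. It contains $\psi_{\ell\lambda_1}$ for all $\ell\ge1$.*

The equation $x+x'=1$ has only finitely many solutions in units of $R$, see [La]. The powers of $q$ are distinct units. So $1-q^\ell$ is a non-unit for some prime $\ell>3$. Let $F$ be the residue field at a maximal ideal containing it. Then $q$ has order $\ell$ in $F$.

Let $\zeta\in\mathbb C$ be a primitive $\ell$-th root of $1$. The quantum Frobenius map $\operatorname{Fr}$ takes $\dot{\mathbf U}_{\mathbb Z[\zeta]}$ with $v=\zeta$ onto $\dot{\mathbf U}_{\mathbb Z[\zeta]}$ with $v=1$, compatibly with comultiplication ([L1, 35.1], [SZ, 2.5]). It takes $\dot{\mathbf U}_\zeta^\imath$ into $\dot{\mathbf U}_1^\imath$, by [BSa, 4.1]. So its transpose is a ring homomorphism $\operatorname{Fr}^*:\mathbf A_{\mathbb Z}\to\mathbf A_{\mathbb Z[\zeta]}$, with $v=1$ on the left and $v=\zeta$ on the right (compare [SZ, Theorem A]). It satisfies
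$$\operatorname{Fr}^*(\operatorname{Fr}(u)f)=u\operatorname{Fr}^*(f).$$

The pull-back of $\Lambda_{\lambda,1}$ under $\operatorname{Fr}$ is a quotient of $\Lambda_{\ell\lambda,\zeta}$. On the latter, $\delta_\lambda$ induces an invariant form with value $1$ at $\eta_{\ell\lambda}$. By 4.2(a) this form is $\delta_{\ell\lambda}$. Thus $\operatorname{Fr}^*(\psi_\lambda)=\psi_{\ell\lambda}$.

We apply $\operatorname{Fr}^*$ to (a) and extend scalars along $\mathbb Z[\zeta,1/n]\to F$, $\zeta\mapsto q$. The result is $1\in J_F$, which contradicts (b). ∎

## 5. From the open orbit to the symmetric space

**5.1.** It remains to see that no prime of $\mathbf A_q$ meets $\Psi$. We first recall the universal $K$-matrix.

Let $\mathcal R$ be the universal $R$-matrix, so that $\mathcal R\Delta=\Delta^{op}\mathcal R$. Let $V=\Lambda_{2\rho,\mathcal A}$. There is $\mathcal K\in GL_{\mathcal A}(V)$ with the following properties.

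(a) *$\mathcal K$ commutes with $\dot{\mathbf U}^\imath$.*

(b) *The element $\mathcal R_{21}(1\otimes\mathcal K)\mathcal R$, with its second factor acting on $V$, lies in $\mathbf U^\imath\otimes\operatorname{End}(V)$.*

The operator is constructed in [BK], [BW, §4], and (b) is Kolb's theorem [Ko, (1.2), §3]. (In [Ko] the parameters are taken invariant under the diagram automorphism $-w_0\tau$. This can be arranged by conjugating $\mathbf U^\imath$ by an element of $T$.)

Explicitly, $\mathcal K$ is the product of the quasi $K$-matrix, a diagonal operator with entries units of $\mathcal A$, braid group operators, and the diagram automorphism. The first factor is unipotent, preserves the grading by $X/\Xi$, and is integral by [BW, 5.3]. The other factors together take the weight $\mu$ to $\theta\mu$. This accounts for the integrality of $\mathcal K^{\pm1}$ and for the idempotents in (a).

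Let $\mathcal R'$ be $\mathcal R_{21}$ or $\mathcal R^{-1}$. It acts on $\mathbf A_{\mathcal A}\otimes V$. For $f\in\mathbf A_{\mathcal A}$ let $\mathcal R'[f]$ be the matrix, with entries in $\mathbf A_{\mathcal A}$, of the map $\xi\mapsto\mathcal R'(f\otimes\xi)$.

**Lemma 5.2.** *There is an invertible element $\mathbf M$ of the algebra $\operatorname{End}(V)\otimes\mathbf A_{\mathcal A}^{op}$ such that*
$$\mathcal R_{21}[f]\,\mathbf M=\mathbf M\,\mathcal R^{-1}[f]\qquad\text{for all }f\in\mathbf A_{\mathcal A}.$$

We regard $\operatorname{End}(V)\otimes\mathbf O_{\mathcal A}^{op}$ as an algebra of maps $\dot{\mathbf U}\to\operatorname{End}(V)$, with product $(HH')(u)=\sum H(u_{(2)})H'(u_{(1)})$. The representation $\varrho$ on $V$ is an element of it, with inverse $\varrho\circ S^{-1}$. Put $\mathbf M=\varrho^{-1}\mathcal K\varrho$, so that
$$\mathbf M^{\pm1}(u)=\sum S^{-1}(u_{(2)})\,\mathcal K^{\pm1}u_{(1)} .$$
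For $x\in\mathbf U^\imath$, the coideal property and 5.1(a) give
$$\sum S^{-1}(x_{(2)})\mathcal K^{\pm1}x_{(1)}=\epsilon(x)\mathcal K^{\pm1}.$$
Also $\mathbf M^{\pm1}(1_\mu u)=0$ for $\mu\notin\Xi$, since $\mathcal K$ preserves the grading by $X/\Xi$. So the entries of $\mathbf M^{\pm1}$ lie in $\mathbf A_{\mathcal A}$.

It is enough to prove the identity for $f(u)=\delta(um)$, where $\delta=\delta_\lambda$ and $m\in\Lambda_\lambda$. Then $\mathcal R'[f](u)=(\delta u\otimes1)\mathcal R'(m\otimes\cdot)$. Put
$$H_{\mathcal R'}(u)=(\delta\otimes1)\mathcal R'(um\otimes\cdot).$$
For both choices of $\mathcal R'$ we have $\mathcal R'\Delta^{op}=\Delta\mathcal R'$. This says that
$$H_{\mathcal R'}\,\varrho=\varrho\,\mathcal R'[f].$$
Since $\delta$ is invariant, 5.1(b) gives $(\delta\otimes1)\mathcal R_{21}(1\otimes\mathcal K)\mathcal R=\delta\otimes\mathcal K$. This says that
$$H_{\mathcal R_{21}}\mathcal K=\mathcal KH_{\mathcal R^{-1}}.$$
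Conjugating the last equality by $\varrho$ proves the lemma. ∎

**Proposition 5.3.** *Let $q$ be admissible and $\lambda\in\Xi^+$. The ideal $J$ of $\mathbf A_q$ generated by $\psi_\lambda$ is $\mathbf A_q$.*

The ideal $J$ is graded. We claim that it is stable under the $E_i$. For $q\ne1$ this follows from $E_i\psi_\lambda=0$ and the formula for $\Delta(E_i)$. For $q=1$ that formula gives, for $f,f'$ of weights $\mu,\mu'$,
$$E_i\{f,f'\}=\{E_if,f'\}+\{f,E_if'\}+(\alpha_i,\mu)fE_if'-(\alpha_i,\mu')f'E_if .$$
So $\{f\in J;\ E_if\in J\}$ is a Poisson ideal containing $\psi_\lambda$, and the claim follows.

Let $f\in J$ be homogeneous. In one of $\mathcal R_{21},\mathcal R^{-1}$ the first factor involves only $\mathbf U^+$ and weight operators; call it $\mathcal R^+$ and call the other one $\mathcal R^-$. The entries of $\mathcal R^+[f]$ lie in $J$. One of the two entries of $\mathcal R^-[f]$ which join the weights $2\rho$ and $2\rho-\alpha_i$ is $\pm(v_i-v_i^{-1})F_if$ times a power of $v$.

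If $q\ne1$, Lemma 5.2 shows that the entries of $\mathcal R^-[f]$ lie in $J$. So $F_if\in J$.

If $q=1$, write $\mathcal R^\pm=1+(v-1)r^\pm+\cdots$. Dividing the identity in 5.2 by $v-1$, we see that one of
$$r^+[f]\mathbf M-\mathbf Mr^-[f],\qquad r^-[f]\mathbf M-\mathbf Mr^+[f]$$
equals $\pm\{f,\mathbf M\}$. The entries of $\{f,\mathbf M\}$ and of $r^+[f]$ lie in $J$. Hence so do those of $r^-[f]$, and again $F_if\in J$.

Thus $J$ is stable under $\dot{\mathbf U}_q$, and we conclude by 4.5. ∎

**Theorem 5.4.** *Assume that $q\in\mathbb C^*$ is not a root of $1$.*

(a) *The prime ideals of $\mathbf A_q$ and the Poisson prime ideals of $\mathbb C[K\backslash G]$ are both indexed by the pairs $(y,\mathfrak p)$ with $y\le w_0w_\bullet$ and $\mathfrak p\in\operatorname{Spec}Z_y$. Here $Z_y$ is a Laurent polynomial algebra in $\dim\ker(1-yw_0\tau)$ variables. On both sides the inclusions are given by 3.3(a).*

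(b) *The resulting bijection is a $T$-equivariant homeomorphism.*

(c) *The primitive ideals of $\mathbf A_q$ and the symplectic leaves of $K\backslash G$ both correspond to the pairs with $\mathfrak p$ maximal. The resulting bijection is a homeomorphism, where the set of leaves has the quotient of the Zariski topology.*

For a noetherian ring, the primes of an Ore localization correspond to the primes disjoint from the Ore set [GW, 10.20]. In the Poisson case this correspondence preserves Poisson primes. So by 4.2(d), 4.4 and 5.3, the map $J\mapsto\iota^{-1}(J)$ is an isomorphism from the ordered set of primes of $\mathbf D_q$ onto that of $\mathbf A_q$. The same holds at $q=1$. Now (a) follows from 2.3(b), 2.6(a) and 3.3, except for the number of variables.

The space $\Xi\otimes\mathbb Q$ and its orthogonal complement are the $(-1)$- and $(+1)$-eigenspaces of $\theta$. By 2.6(b), $L_y\otimes\mathbb Q$ is therefore defined by $y^{-1}\gamma=-\theta w^{-1}\gamma=w_0\tau\gamma$. This completes (a).

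In either spectrum, the closed sets are the finite unions of closures of points. (In the Poisson case we use that the minimal primes over a Poisson ideal are Poisson.) So an isomorphism of ordered sets is a homeomorphism. On both sides $T$ acts on the pairs $(y,\mathfrak p)$ through the same grading of $Z_y$. This proves (b).

The algebra $\mathbf A_q$ is noetherian and finitely generated over $\mathbb C$, and it has finitely many $T$-stable primes. By [BG1, II.8.4], its primitive ideals are the primes which are maximal in their strata. By [G1, 4.1–4.3], the same is true of the Poisson primitive ideals of $\mathbf A_1$, and these form a topological quotient of $K\backslash G$. The quotient map sends a point to the largest Poisson ideal vanishing at it. It remains to show that its fibres are the leaves.

Let $J$ be the Poisson primitive ideal attached to $(y,\mathfrak p)$, let $Y$ be its zero set, and let $Y^\circ$ be the fibre over $J$. Then $Y^\circ$ is obtained from $Y$ by removing the zero sets of the graded primes attached to the $y'>y$. So it is open and dense in the irreducible variety $Y$.

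The singular locus of $Y$, and the locus in $Y$ where the rank of the Poisson tensor drops, are defined by Poisson ideals strictly larger than $J$. Hence they do not meet $Y^\circ$. By 2.3(a) we have $\dim Y=\dim\operatorname{Spec}\mathbf D_{y,1}^\circ-\operatorname{rk}L_y$. By 3.4(a), $Y^\circ$ is therefore a connected symplectic manifold. Since $Y^\circ$ is a union of leaves [BGo, 3.6], it is a single leaf. This proves (c), and with it (I). ∎

**5.5.** For primitive ideals the rule 3.3(a) takes a simple form. Let $\chi,\chi'$ be characters of $Z_y,Z_{y'}$. The following three conditions are equivalent.

(i) The primitive ideal attached to $(y,\chi)$ is contained in the one attached to $(y',\chi')$.

(ii) The leaf attached to $(y',\chi')$ lies in the closure of the leaf attached to $(y,\chi)$.

(iii) We have $y\le y'$; any $\gamma\in L_y$ with $\langle\gamma,\beta^\vee\rangle\ge0$ for all $\beta\in\Pi_{y,y'}$ is orthogonal to $\Pi_{y,y'}$; and $\chi(z_\gamma)=\chi'(g_{y,y'}(z_\gamma))$ for all such $\gamma$.

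For example, take $SO_3\backslash SL_3$. The primitive ideals attached to an element $y$ of length $0,1,2,3$ form a torus of dimension $1,0,1,2$ respectively. For $y=1$ the line $L_y\otimes\mathbb Q$ is spanned by the difference of the two fundamental weights. By (iii), a primitive ideal with $y=1$ lies in neither of the two with $l(y')=1$, and it lies in every one with $l(y')\ge2$.
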